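# Ginzburg–Landau minimizers with an arbitrary vacuum manifold: quantization and quadratic isoperimetric inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Canevari, Fu and Wang proved that, when the vacuum manifold has finite fundamental group, the energy of local minimizers of Ginzburg–Landau-type functionals concentrates on a codimension-two stationary varifold with quantized density. We determine, in every dimension $n\ge3$, exactly which vacuum manifolds have the quantization property. They are those satisfying a quadratic isoperimetric inequality for discs with holes. This class contains all manifolds with virtually abelian fundamental group and all negatively curved manifolds. Outside it, a whole interval of densities occurs. For finite fundamental groups we remove the energy hypothesis, prove a uniform weak-$L^2$ gradient bound, and show that the limit varifold minimizes mass among its diffeomorphic images.

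## 1. Introduction

### 1.1. Setting

Let $n\ge3$ and $k=n-2$. Let $\mathcal N\subset\mathbb R^m$ be a closed connected smooth submanifold. Let $f\ge0$ be smooth, with $f^{-1}(0)=\mathcal N$ and $\liminf_{|y|\to\infty}f(y)>0$, and with $D^2f$ positive definite on the normal spaces of $\mathcal N$. Put
$$e_\varepsilon(u)=\tfrac12|\nabla u|^2+\varepsilon^{-2}f(u),\qquad E_\varepsilon(u,U)=\int_Ue_\varepsilon(u),\qquad\lambda=|\log\varepsilon|.$$
A *local minimizer* in a bounded domain $\Omega\subset\mathbb R^n$ minimizes $E_\varepsilon$ on every ball $B\Subset\Omega$ for its own boundary values.

A sequence $u_i$ of local minimizers of $E_{\varepsilon_i}$, with $\varepsilon_i\to0$, is *admissible* if $|u_i|\le M$ for some $M$ and
$$\mu_i:=\lambda_i^{-1}e_{\varepsilon_i}(u_i)\,dx\rightharpoonup\mu$$
as Radon measures in $\Omega$. All our statements concern the interior of $\Omega$. By the monotonicity formula, the density
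$$\theta(x)=\lim_{r\to0}\frac{\mu(B_r(x))}{\omega_kr^k}$$
exists everywhere in $\Omega$.

Let $D$ be the unit disc. For a loop $\gamma:\partial D\to\mathcal N$, let $L(\gamma)$ be its length and let $\mathcal E(\gamma)=\frac12\int|\gamma'|^2\ge L(\gamma)^2/4\pi$. A *filling* of a Lipschitz loop $\gamma$, with *holes* $\gamma_1,\dots,\gamma_p$, is a Lipschitz map $F:\Sigma\to\mathcal N$ with boundary loops $\gamma,\gamma_1,\dots,\gamma_p$. Here $\Sigma$ is $\overline D$ minus $p\ge0$ open discs whose closures are disjoint and lie in $D$. Set
$$|\gamma|_*=\inf\Big\{\sum_j\mathcal E(\gamma_j):\ \gamma_1,\dots,\gamma_p\text{ are the holes of a filling of }\gamma\Big\}.$$
This depends only on the free homotopy class of $\gamma$. It is the norm of [CFW1] and the singular energy of [MRS]. Let $\Lambda$ be its set of values.

By Arzelà–Ascoli, only finitely many free homotopy classes contain a loop with energy below a given bound. So the set $\Lambda'$ of finite sums of minimal energies of classes is locally finite, the infimum above is attained, and $\Lambda\subset\Lambda'$. For $\kappa\in\Lambda$, let $\kappa^+$ be the next element of $\Lambda'$. The first positive element is $\kappa_1=\operatorname{sys}(\mathcal N)^2/4\pi$, with $\kappa_1=\infty$ if $\mathcal N$ is simply connected.

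### 1.2. Previous results

For $\mathcal N=\mathbb S^1$ the theory goes back to Lin–Rivière [LR] and Bethuel–Brezis–Orlandi [BBO]. In that case $\mu$ is known to split into a diffuse and a concentrated part [BOS, St]. For Dirichlet problems, Monteil–Rodiac–Van Schaftingen [MRS] treat every $\mathcal N$ in dimension two, and Canevari–Orlandi [CO] treat abelian $\pi_1(\mathcal N)$ by $\Gamma$-convergence.

The best result for local minimizers and general targets is due to Canevari, Fu and Wang [CFW1, Theorem 1.2], following three-dimensional work in [Ca, WZ, BSV]. It assumes that **$\pi_1(\mathcal N)$ is finite**, that $|u_i|\le M$, and that $E_{\varepsilon_i}(u_i,\Omega)\le M(\lambda_i+1)$. It concludes that $\mu$ is a stationary rectifiable $k$-varifold with $\theta\in\Lambda$ almost everywhere. Off $\operatorname{supp}\mu$, the energies are locally bounded and $u_i$ subconverges to a minimizing harmonic map.

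The sequel [CFW2] also assumes that $\pi_1(\mathcal N)$ is finite. It treats Dirichlet minimizers in strongly convex domains of $\mathbb R^3$. It proves $W^{1,p}$ bounds for $p<2$ and potential bounds up to the boundary, extending the Landau–de Gennes estimates of [FWW]. It also shows that the limit network solves a homotopical Plateau problem.

### 1.3. New results

Call a filling *optimal* if $\sum\mathcal E(\gamma_j)=|\gamma|_*$. Let $A(\gamma)$ be the infimum of the areas, counted with multiplicity, of the optimal fillings of $\gamma$. For $\kappa\in\Lambda$ consider the condition

> $(Q_\kappa)$ There is $C_\kappa$ such that $A(\gamma)\le C_\kappa L(\gamma)^2$ whenever $|\gamma|_*=\kappa$.

We say that $(Q)$ holds if $(Q_\kappa)$ holds for every $\kappa\in\Lambda$.

Condition $(Q_0)$ is the quadratic isoperimetric inequality in the universal cover. By the Filling Theorem [Br], it holds exactly when $\pi_1(\mathcal N)$ has at most quadratic Dehn function. So it holds for hyperbolic, CAT(0) and automatic groups. It fails for the Heisenberg nilmanifold, whose Dehn function is cubic.

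**Theorem 1 (classification).** *Fix $n\ge3$. For the "only if" statements, assume also that $y\cdot Df(y)\ge0$ for large $|y|$.*

*(a) One has $\theta\in\Lambda$ $\mathcal H^k$-a.e. for every admissible sequence if and only if $(Q)$ holds.*

*(b) There is $c>0$ such that $\theta\notin(0,c)$ $\mathcal H^k$-a.e. for every admissible sequence if and only if $\pi_1(\mathcal N)$ has at most quadratic Dehn function.*

*(c) The support of $\mu$ is $k$-rectifiable for every admissible sequence if and only if $\pi_1(\mathcal N)$ is finite.*

*More precisely, under the extra assumption on $f$, if $(Q_\kappa)$ fails and $\theta_0\in(\kappa,\kappa^+)$, then some admissible sequence in $D\times B_1^k$ has $\mu=\theta_0\mathcal H^k\llcorner(\{0\}\times B_1^k)$.*

By (c), a diffuse part is unavoidable when the group is infinite. The next theorem describes $\mu$ in that case. It also applies to **every** $\mathcal N$ if the sequence satisfies

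> $(W)$ $\nabla u_i$ is bounded in $L^1_{\rm loc}(\Omega)$.

**Theorem 2 (structure).** *Let $(u_i)$ be admissible, and assume $(Q_0)$ or $(W)$.*

*(i) There is a relatively closed $k$-rectifiable set $S$, of locally finite $\mathcal H^k$ measure, such that*
$$\mu=\rho\,dx+\theta\,\mathcal H^k\llcorner S.$$
*Here $\theta\ge\kappa_1$ a.e. on $S$, and $\rho\in L^q_{\rm loc}(\Omega\setminus S)$ for some $q>1$. Moreover, $\rho=0$ if and only if $\lambda_i^{-1/2}\nabla u_i\to0$ in $L^1_{\rm loc}(\Omega)$. In particular, $(W)$ implies $\rho=0$.*

*(ii) There is a symmetric matrix field $\mathsf T$ with $-I\le\mathsf T\le I$ such that*
$$\int_S\theta\operatorname{div}_SX\,d\mathcal H^k+\int_\Omega\rho\,\mathsf T:DX\,dx=0\qquad\text{for all }X\in C^1_c(\Omega,\mathbb R^n).$$
*In particular, the varifold $(S,\theta)$ is stationary if $\rho=0$.*

*(iii) If $(Q)$ or $(W)$ holds, then $\theta\in\Lambda$ a.e. on $S$. If in addition $\rho=0$, then*
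$$\int_{S\cap B}\theta\,d\mathcal H^k\le\int_{S\cap B}\theta\,J_S\phi\,d\mathcal H^k\tag{1.1}$$
*for every ball $B\Subset\Omega$ and every $C^1$ diffeomorphism $\phi$ of $B$ equal to the identity near $\partial B$. Here $J_S\phi$ is the tangential Jacobian.*

*(iv) If $(Q_0)$ holds and $U\Subset U'\Subset\Omega\setminus S$ are open, then for large $i$*
$$E_{\varepsilon_i}(u_i,U)\le C\big(1+\|\nabla u_i\|_{L^1(U')}^2\big),$$
*with $C$ independent of $i$. If $(W)$ holds too, a subsequence converges in $H^1_{\rm loc}(\Omega\setminus S)$ to a locally minimizing harmonic map $u_*$. The convergence is locally uniform off $S\cup\operatorname{sing}u_*$, and $\operatorname{sing}u_*$ is $(n-3)$-rectifiable.*

**Theorem 3 (finite groups, with no energy hypothesis).** *Let $\pi_1(\mathcal N)$ be finite, $0<\varepsilon\le\frac12$ and $U\Subset\Omega$. Every local minimizer with $|u|\le M$ satisfies*
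$$\frac{E_\varepsilon(u,U)}{|\log\varepsilon|}+\sup_{t>0}\,t\,\big|U\cap\{e_\varepsilon(u)>t\}\big|+\int_U\frac{f(u)}{\varepsilon^2}\le C(n,f,M,U,\Omega).$$

Thus, for finite $\pi_1(\mathcal N)$, every uniformly bounded sequence of local minimizers with $\varepsilon_i\to0$ has an admissible subsequence satisfying $(W)$. Theorem 2 then gives the conclusions of [CFW1] without the energy assumption, together with (1.1). Since $|S|=0$, equi-integrability also gives $u_i\to u_*$ in $W^{1,p}_{\rm loc}(\Omega)$ for all $p<2$, across the defect set, and $\nabla u_*\in L^{2,\infty}_{\rm loc}(\Omega)$.

**Proposition 4.** *Condition $(Q)$ holds if $\pi_1(\mathcal N)$ is virtually abelian, or if $\mathcal N$ admits a metric of negative sectional curvature.*

This covers finite and abelian fundamental groups and all closed surfaces. By the Cheeger–Gromoll theorem, it also covers all homogeneous spaces of compact Lie groups.

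We do not claim that $(S,\theta)$ is stationary by itself when $\rho\ne0$. Unlike the three-dimensional Plateau result of [CFW2], (1.1) does not allow changes of topology.

**Sources of the methods.** The grid construction follows Luckhaus [Lu] and [Ca, CFW1]. Caccioppoli inequalities with a small parameter, and the universal bounds they yield, go back to Hardt–Kinderlehrer–Lin [HKL]. The passage from area to energy uses Morrey's conformal reparametrization; for discs without holes compare Lytchak–Wenger [LW]. We also use the ball construction of Jerrard and Sandier [Je, Sa], a blow-up argument of Ambrosio–Soner [AS], and a covering idea from [BBO].

## 2. Standard tools

Constants depend only on $n,f,M$ unless stated otherwise. Enlarge $M$ so that $\mathcal N\subset\mathbb B:=\{|y|\le M\}$. All maps below take values in $\mathbb B$.

Let $d=\operatorname{dist}(\cdot,\mathcal N)$. Then $C^{-1}d^2\le f\le Cd^2$ on $\mathbb B$. Fix $\delta_0>0$ such that the nearest-point projection $\Pi$ is smooth on $\{d\le\delta_0\}$. On lower-dimensional sets, $E_\varepsilon$ uses the tangential gradient and Hausdorff measure. We write $\langle G\rangle_B$ for the mean of $G$ over $B$.

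**(T1) Gradient bound and monotonicity.** A local minimizer is smooth and solves $\Delta u=\varepsilon^{-2}Df(u)$. Interior estimates give
$$|\nabla u(x)|\le C/\min\{\varepsilon,\operatorname{dist}(x,\partial\Omega)\}.\tag{2.1}$$
Put $\Theta(x,r)=r^{-k}E_\varepsilon(u,B_r(x))$ and $\mathcal P(U)=\int_U\varepsilon^{-2}f(u)$. The tensor $e_\varepsilon(u)I-\nabla u^{T}\nabla u$ is divergence free. This gives (see [CFW1, §2.7])
$$r\,\partial_r\Theta(x,r)\ge2r^{-k}\mathcal P(B_r(x)).\tag{2.2}$$
The rescaled map $u(x+r\,\cdot)$ is a local minimizer with parameter $\varepsilon/r$.

**(T2) Projecting curves.** Let $I$ be an interval or circle of length comparable to $h\ge\varepsilon$, and let $g\in H^1(I,\mathbb B)$. Then
$$\sup_Id(g)^2\le\langle d(g)^2\rangle_I+2\int_Id(g)|g'|\le C\varepsilon E_\varepsilon(g,I).$$
If $d(g)<\delta_0$, the linear interpolation from $g$ to $\Pi g$ on $I\times[0,h]$ has energy at most $ChE_\varepsilon(g,I)$.

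**(T3) Reparametrization.** Write $\gamma\in H^1([0,h],\mathcal N)$ as $\bar\gamma\circ s$, where $\bar\gamma$ has constant speed and $s:[0,h]\to[0,h]$ is nondecreasing and onto. The homotopy $\bar\gamma\big((1-\frac th)s(x)+\frac thx\big)$ on $[0,h]^2$ fixes the endpoints. It has zero area and energy at most $Ch\int|\gamma'|^2$. In particular, $A$ is invariant under orientation-preserving reparametrization. For $H^1$ loops we set $A(\gamma)=A(\bar\gamma)$.

**(T4) Cones.** If $j\ge3$, the $0$-homogeneous extension of $g\in H^1(\partial B_h^j)$ lies in $H^1(B^j_h)$ and has energy at most $ChE_\varepsilon(g,\partial B_h^j)$. The same holds on cells uniformly bi-Lipschitz to $B_h^j$, and on their products with a fixed compact manifold.

**(T5) Absorption (Simon's lemma).** There is $\vartheta=\vartheta(n)>0$ with the following property. Suppose that a finite measure $\nu$ on $B_1$ satisfies
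$$\nu(B_r(x))\le\vartheta\,\nu(B_{2r}(x))+br^{-n}\qquad\text{whenever }B_{3r}(x)\subset B_1.$$
Then $\nu(B_{1/2})\le Cb$.

Indeed, let $\mathsf Q$ be the supremum of $r^n\nu(B_r(x))$ over these balls. Each $B_{2r}(x)$ is covered by $C(n)$ balls $B_{r/3}(y)$ with $B_r(y)\subset B_1$. Hence $\mathsf Q\le C(n)\vartheta\mathsf Q+b$.

**(T6) Gehring's lemma** [Gi, Chapter V]. After decreasing $\vartheta(n)$, the following holds. Let $0\le G\in L^1(B_R)$ satisfy
$$\langle G\rangle_{B_r(x)}\le\vartheta\langle G\rangle_{B_{2r}(x)}+b\,\langle\sqrt G\rangle_{B_{2r}(x)}^2\qquad\text{whenever }B_{3r}(x)\subset B_R.$$
Then $\langle G^q\rangle_{B_{R/2}}\le C\langle G\rangle_{B_R}^q$, where $q>1$ and $C$ depend only on $n$ and $b$.

## 3. Area and energy in two dimensions

**Lemma 5.** *If $L(\gamma)\le L_0$, then $A(\gamma)\le C(L_0)L(\gamma)^2$.*

*Proof.* A sufficiently short loop is filled, with area at most $CL(\gamma)^2$, by projecting its Euclidean cone. It therefore suffices to bound $A$ on constant-speed loops of length at most $L_0$.

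These loops form a precompact family in $C^0$. Two of them at uniform distance less than $\delta_0$ are joined by the projection of their linear interpolation, which is an annulus of area at most $CL_0$. A finite net gives the bound. ∎

**Lemma 6 (area controls energy).** *Let $\gamma\in H^1(\partial D,\mathcal N)$ and $0<\varepsilon\le\frac12$. There is $w\in H^1(D,\mathbb B)$ with trace $\gamma$ such that*
$$\frac12\int_D|\nabla w|^2\le|\gamma|_*\lambda+C\big(A(\gamma)+\mathcal E(\gamma)\big),\qquad\int_D\frac{f(w)}{\varepsilon^2}\le C|\gamma|_*.$$

*Proof.* Shrinking a planar domain preserves the Dirichlet energy and decreases the potential energy. So we may construct $w$ on a larger disc. By (T3) we may assume that $\gamma$ has constant nonzero speed.

Take an optimal filling $F:\Sigma\to\mathcal N$ of area less than $A(\gamma)+\mathcal E(\gamma)$, and cap off its constant holes. The remaining holes have $\mathcal E(\gamma_j)\ge\kappa_1$, so there are at most $C|\gamma|_*$ of them. Extend $F$ to $\mathbb C$ by $\gamma(z/|z|)$ outside $D$. On the $j$-th removed disc, with centre $a_j$ and radius $r_j$, put
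$$F(a_j+r_jz)=\min\{1,|z|/\varepsilon\}\,\gamma_j(z/|z|).$$
The Dirichlet energy in these discs is at most $|\gamma|_*(\lambda+C)$. Note also that $|\gamma|_*\le\mathcal E(\gamma)$.

On $\Sigma$ consider the measurable metric $g=F^*g_{\mathbb R^m}+\tau|dz|^2$, which is comparable to the Euclidean one. Fix $\tau>0$ so small that $\operatorname{Area}_g(\Sigma)\le A(\gamma)+\mathcal E(\gamma)$. The measurable Riemann mapping theorem [AIM, Chapter 5] gives a quasiconformal homeomorphism $\psi$ of $\mathbb C$ with the following properties: it is conformal for $g$ a.e. on $\Sigma$, it is holomorphic off $\Sigma$, and
$$\psi(z)=z+\sum_{l\ge1}b_lz^{-l}\qquad(|z|>1).$$
The classical estimates for such univalent functions give $\sum l|b_l|^2\le1$ and $\psi(\overline D)\subset\overline D_2$. So there is an absolute constant $R>2$ such that
$$\psi^{-1}(Re^{it})=r(t)e^{i(t+\beta(t))},\qquad1<r(t)\le2R,\qquad|\beta|+|\beta'|\le1.$$

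Set $w=F\circ\psi^{-1}\in H^1(D_R)$. We use conformal invariance of the Dirichlet energy on each region.

- On $\psi(\Sigma)$ the energy is at most $\operatorname{Area}_g(\Sigma)$, because $F^*g_{\mathbb R^m}\le g$.
- On the images of the removed discs it is at most $|\gamma|_*(\lambda+C)$.
- On $D_R\setminus\psi(D)$ it is at most $\mathcal E(\gamma)\log(2R)$.

Each map $z\mapsto\psi(a_j+r_jz)$ is holomorphic from $D$ to $\overline D_2$, so its derivative is at most $4$ on $D_{1/2}$. The image of $D_\varepsilon$ therefore has area at most $16\pi\varepsilon^2$. Since $f(w)=0$ outside these images, the potential estimate follows.

Finally, join $\gamma(t+\beta(t))$ to $\gamma(t)$ on $D_{2R}\setminus D_R$ through the loops $\gamma(t+s\beta(t))$, $0\le s\le1$. This costs at most $C\mathcal E(\gamma)$. ∎

**Lemma 7 (energy controls area).** *For each $\eta\in(0,1)$ there is $C_\eta$ with the following property. Let $w\in H^1(D,\mathbb B)$ have trace $\gamma\in H^1(\partial D,\mathcal N)$, and let $\kappa=|\gamma|_*$. Put*
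$$E=E_\varepsilon(w,D)+2\mathcal E(\gamma)+1,\qquad T=-\log(C_\eta\varepsilon E).$$
*Suppose that $T>0$ and $(1+\eta)E/T\le K$. Then $\kappa\le K$. If moreover $\gamma$ is Lipschitz and $K<\kappa^+$, then $A(\gamma)\le2E+C(K)$.*

*Proof.* Choose $\delta\le\delta_0$ so that $\|D\Pi\|^2\le1+\eta$ on $\{d\le\delta\}$. Extend $w$ by $\gamma(x/|x|)$ outside $D$. Mollify it, and patch with a cutoff supported in $D_2$. We may then assume that:

- $w$ is continuous, and Lipschitz if $\gamma$ is;
- $w$ is smooth in $D_{3/2}$, and $d(w)<\delta/2$ outside $D_{5/4}$;
- $w=\gamma(x/|x|)$ outside $D_2$, and $E_\varepsilon(w,D_4)\le E$.

On $\{\delta/2<d(w)<\delta\}$, the function $d(w)$ is smooth and $|\nabla d(w)|\le C\delta^{-1}\varepsilon e_\varepsilon(w)$. By the coarea formula and Sard's theorem, some regular level $\{d(w)=s\}$, with $\delta/2<s<\delta$, has length at most $C_\eta\varepsilon E=e^{-T}$. So $\{d(w)\ge s\}$ is covered by finitely many closed discs that meet $D_{3/2}$ and have total radius $e^{-T}$.

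Whenever two discs meet, replace them by one disc that contains both and whose radius is the sum of their radii. Dilate the resulting disjoint discs about their centres at exponential rate one, and merge them in the same way when they touch. At time $t\le T$ we have a family $\mathcal B(t)$ of total radius $e^{t-T}\le1$, contained in $D_4$. The annuli swept out are disjoint, so polar coordinates give
$$\int_0^T\sum_{B\in\mathcal B(t)}\mathcal E(w|_{\partial B})\,dt\le E,$$
where each circle is parametrized by angle.

Hence at some time the loops $\gamma_B=\Pi w|_{\partial B}$ satisfy $\sum_B\mathcal E(\gamma_B)\le K$. The map $\Pi w$ on $D_4\setminus\bigcup B$ shows that
$$\kappa\le\sum_B|\gamma_B|_*\le K.$$

The middle sum lies in $\Lambda'$. If $K<\kappa^+$, it therefore equals $\kappa$. Inserting optimal fillings of the $\gamma_B$ then gives an optimal filling of $\gamma$. The area of $\Pi w$ is at most $2E$, and $\sum_BA(\gamma_B)\le C(K)$ by Lemma 5. ∎

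The first assertion gives the usual lower bound (compare [MRS]) in the form we need.

**Corollary 8.** *Given $K,\eta>0$, the following holds for all small $\varepsilon$. If $E_\varepsilon(w,D)+E_\varepsilon(w,\partial D)\le K\lambda$, then $d(w)<\delta_0$ on $\partial D$, and the loop $\gamma=\Pi w|_{\partial D}$ satisfies*
$$|\gamma|_*\le\lambda^{-1}\big(E_\varepsilon(w,D)+CE_\varepsilon(w,\partial D)\big)+\eta.$$

*Proof.* Use (T2) to interpolate from $w$ to $\gamma$ on $D_2\setminus D$, and shrink $D_2$ to $D$. Apply Lemma 7 with a sufficiently small value of its parameter. Since $1\le E\le C(K)\lambda$, we have $T/\lambda\to1$ uniformly. ∎

**Proof of Proposition 4.** Fix $\kappa$. Only finitely many tuples of nontrivial classes have minimal energies summing to $\kappa$. Fix such a tuple, with minimizing representatives $\gamma_1,\dots,\gamma_p$. By Lemma 5, it suffices to show that a loop $\gamma$ of length $L\ge1$ which has a filling with these holes has one of area at most $CL^2$.

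*The virtually abelian case.* Let $\Gamma_0\cong\mathbb Z^l$ be normal and of finite index in $\Gamma=\pi_1(\mathcal N)$. Such a group satisfies $(Q_0)$ [Br]. Join $\gamma$ and the $\gamma_j$ to a base point by paths of bounded length. We obtain elements $g,c_j\in\Gamma$, with word length $|g|\le CL$, and
$$g=\prod_jx_jc_jx_j^{-1}\qquad\text{for some }x_j\in\Gamma.$$
Write $x_j=a_jt_j$, with $a_j\in\Gamma_0$ and $t_j$ in a fixed transversal, and put $b_j=t_jc_jt_j^{-1}$. Since $\Gamma_0$ is abelian and normal,
$$\Phi(a_1,\dots,a_p)=\Big(\prod_ja_jb_ja_j^{-1}\Big)\Big(\prod_jb_j\Big)^{-1}$$
is a homomorphism $\Gamma_0^p\to\Gamma_0$. It belongs to a finite list. Every element of the image of an integer linear map has a preimage of at most proportional size, and $\Gamma_0$ is undistorted in $\Gamma$. So we can choose the $x_j$ with $|x_j|\le CL$.

The corresponding product of conjugates of the $\gamma_j$ is a loop of length at most $CL$. It has a filling of zero area with holes $\gamma_j$. It represents $g$, so by $(Q_0)$ it is joined to $\gamma$ by an annulus of area at most $CL^2$.

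*The negatively curved case.* Measure lengths and areas in the negatively curved metric, which changes them by bounded factors. Given a filling, divide its boundary into $V\le CL$ arcs, at least three on each circle, whose images have length at most one. Triangulate $\Sigma$ using only these $V$ vertices. There are $V+2p-2$ triangles.

Replace the image of every edge by the geodesic homotopic to it with fixed endpoints. Fill each triangle by a geodesic cone in the universal cover. Such straight triangles have uniformly bounded area [Gr, §1.2]. Each boundary arc is joined to its geodesic with bounded area, by Lemma 5. The total area is at most $CL$. ∎

## 4. A Caccioppoli inequality

Put
$$\mathcal D(L)=L^2+\sup\{A(\gamma):\gamma\text{ contractible},\ L(\gamma)\le L\}.$$
This is always finite, by Lemma 5. Under $(Q_0)$ it is at most $CL^2$.

**Proposition 9.** *There is $C_0$ such that, for each $h\in\{\frac12,\frac13,\dots\}$, there are $\varepsilon_h,\eta_h,C_h>0$ with the following property. Let $u$ be a local minimizer in $B_3$, with $\varepsilon\le\varepsilon_h$. Put $E=E_\varepsilon(u,B_2)$ and $a=\int_{B_2}|\nabla u|$. Consider the condition*
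$$E\le\eta_h\lambda\qquad\text{or}\qquad\mathcal P(B_2)\le\eta_h.\tag{4.1}$$

*(a) If (4.1) holds, then $E_\varepsilon(u,B_1)\le C_0hE+C_h\mathcal D(C_ha)$.*

*(b) If $\pi_1(\mathcal N)$ is finite, then $E_\varepsilon(u,B_1)\le C_0hE+C_h\lambda$. If (4.1) also holds, then $E_\varepsilon(u,B_1)\le C_0hE+C_h$.*

*Proof.* We take $\varepsilon_h\le h/2$. Constants without a subscript do not depend on $h$.

**Step 1: the grid.** Subdivide the boundary of a unit cube centred at the origin into cubes of side $h$, and project radially to $\partial B_s$. The $j$-cells are uniformly bi-Lipschitz to $B_h^j$. Averaging over $s\in(1,2)$ and over rotations, we can arrange that the skeleta $\mathcal K^j$ satisfy
$$\int_{\mathcal K^j}G\,d\mathcal H^j\le Ch^{j+1-n}\int_{B_2}G\tag{4.2}$$
for all $j$ and for $G=e_\varepsilon(u)$, $f(u)$ and $|\nabla u|$.

We claim that if (4.1) holds, with $\eta_h$ and $\varepsilon_h$ small, then $d(u)<\delta_0$ on $\mathcal K^1$ and $\Pi u$ is contractible on the boundary of every 2-cell $\sigma$.

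In the first case of (4.1),
$$E_\varepsilon(u,\sigma)+hE_\varepsilon(u,\partial\sigma)\le Ch^{3-n}\eta_h\lambda.$$
Corollary 8, with parameter $\varepsilon/h$, shows that the projected boundary loop is defined and has norm less than $\kappa_1$. So it is contractible.

In the second case, suppose that $d(u)\ge\delta_0$ at a point of $\mathcal K^2$. Then (2.1) gives $\int_{\mathcal K^2}\varepsilon^{-2}f(u)\ge c$, which contradicts (4.2). So $\Pi u$ is defined on all of $\mathcal K^2$, and the claim follows.

Identify the shell $\overline B_s\setminus B_{s-h}$ with $\partial B_s\times[0,h]$. We construct a competitor $w$ equal to $u$ at height $0$. Its values at height $h$ are denoted by $v$.

**Step 2: two-dimensional cells.** Above each vertex $x$, let $w$ move linearly from $u(x)$ to a nearest point of $\mathcal N$ on $[0,h/2]$, and then stay constant. For each edge $I$ we shall arrange that
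$$E_\varepsilon(w,I\times[0,h])\le ChE_\varepsilon(u,I).\tag{4.3}$$

In case (a), use (T2) on $I\times[0,h/2]$ and (T3) on $I\times[h/2,h]$. Then (4.3) holds. The curve $v|_I$ has constant speed, and its length is at most $C_ha$ by (4.2). Extend $v$ to each 2-cell by Lemma 6. The boundary loops are contractible, so
$$Y:=E_\varepsilon(v,\mathcal K^2)\le C_h\mathcal D(C_ha).$$

In case (b), first suppose that $d(u)<\delta_0$ on $I$. Use (T2) on $I\times[0,h/2]$. Let $v|_I$ be a shortest constant-speed geodesic homotopic to $\Pi u|_I$ with fixed endpoints. The boundary loop of $I\times[h/2,h]$ is contractible and, transported to $\partial D$, has $\mathcal E\le ChE_\varepsilon(u,I)$. Lemma 6 and $(Q_0)$ give (4.3).

If instead $d(u)\ge\delta_0$ somewhere on $I$, then $E_\varepsilon(u,I)\ge c/\varepsilon$ by (T2). Let $v|_I$ be any shortest geodesic between its prescribed endpoints. Identify $I\times[0,h]$ with $D_h$. Interpolate linearly from the boundary values to a fixed point of $\mathcal N$ in a layer of width $\varepsilon$. The energy is at most
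$$C\big(\varepsilon E_\varepsilon(u,I)+\varepsilon/h+h/\varepsilon\big)\le ChE_\varepsilon(u,I).$$

In both subcases, the length of $v|_I$ is at most the diameter of the universal cover, which is finite. Extend $v$ to the 2-cells by Lemma 6. With Lemma 5, this gives $Y\le C_h\lambda$. Under (4.1) all the boundary loops are contractible, so $Y\le C_h$.

**Step 3: higher-dimensional cells.** Extend $v$ by (T4) to the cells of dimension at least three, and then to the ball $B_{s-h}$. Its energy on every skeleton of dimension at least two, and on that ball, is at most $CY$.

Extend $w$ by (T4), successively, to the prisms over cells of dimension $j=2,\dots,n-1$. Let $X_j=E_\varepsilon(w,\mathcal K^j\times[0,h])$. By (4.2) and (4.3),
$$X_1\le Ch^{3-n}E,\qquad X_j\le Ch\big(X_{j-1}+h^{j+1-n}E+Y\big).$$
Thus $X_{n-1}\le ChE+CY$. Minimality of $u$ in $B_s$ completes the proof. ∎

**Lemma 10.** *Assume $(Q_0)$. There is $\eta_0\in(0,1)$ such that every local minimizer in $B_2$, with $\varepsilon\le\frac12$, satisfies*
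$$E_\varepsilon(u,B_2)\le\eta_0\lambda\quad\Longrightarrow\quad E_\varepsilon(u,B_{1/2})\le C\big(1+\|\nabla u\|^2_{L^1(B_1)}\big).$$
*If $\pi_1(\mathcal N)$ is finite, the last bound can be replaced by $C$. In that case $E_\varepsilon(u,B_{1/2})\le C\lambda$ holds with no energy assumption.*

*Proof.* Fix $h$ with $C_0h\le\vartheta$. By (2.1) we may assume that $\sqrt\varepsilon\le\varepsilon_h$. We apply (T5) to $\nu=e_\varepsilon(u)\,dx$. Let $B_{3r}(x)\subset B_1$.

Under the energy assumption, monotonicity gives $\Theta(x,2r)\le\Theta(x,1)\le\eta_0\lambda$. If $r<\sqrt\varepsilon$, then $\nu(B_r(x))\le\varepsilon^{k/2}\lambda\le C$. If $r\ge\sqrt\varepsilon$, then $\log(r/\varepsilon)\ge\lambda/2$. So for small $\eta_0$ the map $u(x+r\,\cdot)$ satisfies (4.1), and Proposition 9(a) gives
$$\nu(B_r(x))\le\vartheta\nu(B_{2r}(x))+Cr^{-n}\|\nabla u\|_{L^1(B_1)}^2.$$
For finite groups, Proposition 9(b) replaces the last term by $C$.

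For the final assertion, Proposition 9(b) gives the same inequality with last term $C\lambda$ when $r\ge\varepsilon/\varepsilon_h$. For smaller $r$, (2.1) gives $\nu(B_r(x))\le Cr^n\varepsilon^{-2}\le C$. ∎

## 5. Proof of Theorem 2

### 5.1. The decomposition

By (2.2), $r^{-k}\mu(B_r(x))$ is nondecreasing in $r$. So $\theta$ is locally bounded and upper semicontinuous. Fix $h$ with $2^nC_0h\le\min\{\vartheta,\frac12\}$. Set
$$\eta_*=2^{-k-2}\omega_k^{-1}\min\{\eta_h,\eta_0\},\qquad S=\{\theta\ge\eta_*\},$$
where $\eta_0=1$ if $(Q_0)$ fails. The set $S$ is relatively closed. By the density bounds, $\mu\llcorner S$ and $\mathcal H^k\llcorner S$ are locally comparable.

By Besicovitch differentiation, $\mu\llcorner S$ has density $\theta$ at almost every point of $S$. Preiss's theorem [Pr] states that a Radon measure with positive finite $k$-density almost everywhere is $k$-rectifiable. Hence $S$ is rectifiable and $\mu\llcorner S=\theta\mathcal H^k\llcorner S$. Moreover, for $\mathcal H^k$-a.e. $x\in S$,
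$$r^{-k}\mu(x+r\,\cdot)\rightharpoonup\theta(x)\mathcal H^k\llcorner T_xS\qquad(r\to0).\tag{5.1}$$

Let $g$ be any subsequential weak $L^2_{\rm loc}$ limit of $\lambda_i^{-1/2}|\nabla u_i|$. Then $\frac12g^2dx\le\mu$.

Fix $x_0\notin S$. By monotonicity there is $R>0$ such that
$$\mu(\overline B_r(x))<2\eta_*\omega_kr^k\qquad\text{for }x\in B_R(x_0),\ r\le R.\tag{5.2}$$
For each fixed ball $B_{3r}(x)\subset B_R(x_0)$, Proposition 9(a) therefore applies to $u_i(x+r\,\cdot)$ when $i$ is large. Divide by $\lambda_i$ and pass to the limit, first for radii whose spheres carry no mass and then for all radii by monotone convergence. We obtain
$$\mu(B_r(x))\le C_0h\,\mu(B_{2r}(x))+Cr^{-n}\Big(\int_{B_{2r}(x)}g\Big)^2.\tag{5.3}$$
Under $(Q_0)$ this uses $\mathcal D(L)\le CL^2$. Under $(W)$ the term involving $\mathcal D$ is bounded in $i$, and so disappears in the limit.

At almost every point $x$ for the Lebesgue-singular part of $\mu$, we have
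$$r^{-n}\mu(B_r(x))\to\infty,\qquad\int_{B_r(x)}g^2=o\big(\mu(B_r(x))\big).$$
At such a point outside $S$, (5.3) and Cauchy–Schwarz give $\mu(B_r(x))\le2^{-n}\mu(B_{2r}(x))$ for all small $r$. This contradicts the first limit. Hence $\mu=\rho\,dx$ outside $S$.

Since $g^2\le2\rho$, (5.3) and (T6) give $\rho\in L^q_{\rm loc}(\Omega\setminus S)$. Letting $r\to0$ in (5.3) gives
$$\tfrac12g^2\le\rho\le Cg^2\qquad\text{a.e.}$$
This holds for every subsequential limit $g$, which proves the criterion for $\rho=0$. Part (i) is now proved, except for the bound $\theta\ge\kappa_1$, which is proved in §5.3.

### 5.2. Parts (ii) and (iv)

Along a subsequence, the divergence-free measures
$$\lambda_i^{-1}\big(e_{\varepsilon_i}(u_i)I-\nabla u_i^T\nabla u_i\big)\,dx$$
converge to $\mathsf T\mu$. Here $\mathsf T$ is symmetric, $-I\le\mathsf T\le I$, and $\operatorname{tr}\mathsf T\ge k$.

Blow up at a $\mu$-Lebesgue point $x\in S$ of $\mathsf T$ where (5.1) holds. We get $\int_{T_xS}\mathsf T(x):DX\,d\mathcal H^k=0$ for all test fields $X$. Take $X(y)=\chi(y)(\nu\cdot y)\xi$, where $\chi$ is a cutoff, $\nu\perp T_xS$ and $\xi\in\mathbb R^n$. This gives $\mathsf T(x)\nu=0$. The bounds on $\mathsf T$ and its trace then force $\mathsf T(x)$ to be the orthogonal projection onto $T_xS$. This proves (ii).

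The estimate in (iv) follows from (5.2), Lemma 10 and a finite covering. Under $(W)$ the energies are then locally bounded in $\Omega\setminus S$. The remaining assertions are the known compactness theorem for uniformly bounded local minimizers with bounded energy: strong convergence to a minimizing harmonic map [CL], uniform convergence off its singular set [CLR], and rectifiability of that set [NV]. These results, collected in [CFW1, §2.8], do not involve $\pi_1(\mathcal N)$.

### 5.3. Quantization and minimality

Let $\phi$ be as in (iii), extended by the identity. Define
$$E^\phi_\varepsilon(w,U)=E_\varepsilon(w\circ\phi^{-1},\phi(U))=\int_U\Big(\tfrac12|\nabla w\,(D\phi)^{-1}|^2+\varepsilon^{-2}f(w)\Big)|\det D\phi|.$$
For a ball $B'$, let $m_i(B')$ be the infimum of $E^\phi_{\varepsilon_i}(w,B')$ over maps with $w=u_i$ on $\partial B'$.

**Lemma 11.** *Let $x\in S$ satisfy (5.1), and let $\kappa=\max(\Lambda\cap[0,\theta(x)])$. Assume $(W)$, or assume $(Q_{\kappa'})$ for all $\kappa'\le\kappa$ in $\Lambda$. Then*
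$$\limsup_{r\to0}\limsup_{i\to\infty}\frac{m_i(B_r(x))}{\lambda_i\omega_kr^k}\le\kappa\,J_S\phi(x).$$

*Proof.* Rescale $B_r(x)$ to $B_1$. Write $u$ for the rescaled map, $\varepsilon=\varepsilon_i/r$ and $\theta=\theta(x)$. Note that $\lambda/\lambda_i\to1$. Use coordinates $(y,z)\in\mathbb R^2\times\mathbb R^k$ in which $T_xS=\{y=0\}$.

Fix a small $\delta>0$. Below, $o(1)$ denotes a quantity with $\lim_{r\to0}\limsup_i|o(1)|=0$ for this fixed $\delta$. We take $r$ small and then $i$ large. Constants $C$ may depend on $\theta$ and $\phi$, but not on $\delta,r,i$. At the price of a factor $1+o(1)$, we replace $D\phi$ in $E^\phi_\varepsilon$ by the constant matrix $G=D\phi(x)$. Put $J=J_S\phi(x)$.

**Step 1: a cylinder.** By (5.1) and Fubini, there are $a\in(\delta,2\delta)$ and $b\in(1-3\delta,1-2\delta)$ such that
$$\int_{\partial D_a\times B_1^k}e_\varepsilon(u)=o(1)\lambda,\qquad\int_{D_{2\delta}\times\partial B_b^k}e_\varepsilon(u)\le C\lambda.\tag{5.4}$$
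Under $(W)$ we also require that $\int_{\partial D_a\times B_1^k}|\nabla u|$ be bounded independently of $i$. The cylinder $Z=D_a\times B_b^k$ lies in $B_1$, and (5.1) gives
$$E_\varepsilon(u,Z)\le(\theta\omega_k+o(1))\lambda,\qquad E_\varepsilon(u,B_1\setminus Z)\le(C\delta+o(1))\lambda.\tag{5.5}$$

**Step 2: reduction to one loop.** For $z_0\in B_b^k$ and $a/2\le|y|\le a$, define
$$w(y,z)=u\big(ay/|y|,\,(1-t)z_0+tz\big),\qquad t=2|y|/a-1.$$
Then $w=u$ where $|y|=a$, and $w$ is independent of $z$ where $|y|=a/2$. Its energy density is at most $C\delta^{-2}$ times that of $u$ at the image point.

For $\varphi\ge0$ and $t\in[0,1]$,
$$\int_{B_b^k}\int_{B_b^k}\varphi((1-t)z_0+tz)\,dz\,dz_0\le2^k|B_b^k|\int_{B_b^k}\varphi.$$
To see this, integrate first in $z$ if $t\ge\frac12$, and first in $z_0$ otherwise.

By (5.4), the energy of $w$ therefore has mean $o(1)\lambda$ over $z_0$. So does $E_\varepsilon(u(\cdot,z_0),\partial D_a)$. By (5.5), the mean of $E_\varepsilon(u(\cdot,z_0),D_a)$ is at most $(\theta+C\delta)\lambda$. After increasing $C$ by one, Markov's inequality shows that this last bound holds on a fraction at least $c\delta$ of the points $z_0$. Among these, choose $z_0$ so that the first two quantities are at most $C/\delta$ times their means. Under $(W)$, impose the same requirement on the length of $u(\cdot,z_0)|_{\partial D_a}$.

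By Corollary 8, the loop $\gamma=\Pi u(a\,\cdot,z_0)$ is defined and $|\gamma|_*\le\theta+C\delta$. Since $\Lambda$ is locally finite, for small $\delta$ we get
$$|\gamma|_*\le\kappa,\qquad\mathcal E(\gamma)=o(1)\lambda,\qquad A(\gamma)=o(1)\lambda.\tag{5.6}$$
The area bound follows from the conditions $(Q_{\kappa'})$, or from Lemma 5 under $(W)$.

**Step 3: the core.** Let $p(y,z)=y$ and $Q=p(G^TG)^{-1}p^T$. Jacobi's identity for complementary minors gives $\det Q=J^2/(\det G)^2$. Put $H=(\det Q)^{-1/4}Q^{1/2}$, so that $\det H=1$. For a map $W$ depending only on $y$, the gradient term in $E^\phi_\varepsilon$ is then $\frac J2|\nabla W\,H|^2$.

Let $s=a/(8\|H\|)$. Define $W$ on $D_{a/2}$ as follows.

- On $D_{a/2}\setminus D_{a/4}$, interpolate from $u(ay/|y|,z_0)$ to $\gamma(y/|y|)$ by (T2).
- Between $\partial D_{a/4}$ and the ellipse $sH(D)$, put $W=\gamma(y/|y|)$.
- In the ellipse, put $W(y)=W_0(H^{-1}y/s)$, where $W_0$ is given by Lemma 6 for the reparametrized loop $\xi\mapsto\gamma(H\xi/|H\xi|)$.

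The first two regions cost $o(1)\lambda$. In the ellipse, $\int|\nabla W\,H|^2=\int_D|\nabla W_0|^2$, and the potential energy is bounded. Set $w(y,z)=W(y)$ for $|y|<a/2$. By (5.6),
$$E^\phi_\varepsilon(w,Z)\le(\kappa J\omega_k+o(1))\lambda.$$

**Step 4: the ends.** The core is independent of $z$, and the rest of $w$ has energy $o(1)\lambda$. So we can choose $b'\in(b-2\delta,b-\delta)$ with $E_\varepsilon(w,D_a\times\partial B^k_{b'})\le C\lambda$.

In polar coordinates for $z$, the region $D_a\times(B^k_b\setminus B^k_{b'})$ is $Y\times\mathbb S^{k-1}$, where $Y=D_a\times(b',b)$ is uniformly bi-Lipschitz to $B_\delta^3$. Prescribe $w$ on the face $|z|=b'$ and $u$ on the other faces. These data match where $|y|=a$. By (5.4), their energy is at most $C\lambda$. Redefine $w$ in this region by taking the cone in the $Y$ variable. By (T4), this costs at most $C\delta\lambda$.

Now $w=u$ on $\partial Z$. Extend $w$ by $u$ and use (5.5):
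$$E^\phi_\varepsilon(w,B_1)\le(\kappa J\omega_k+C\delta+o(1))\lambda.$$
Letting $\delta\to0$ proves the lemma. ∎

First take $\phi=\mathrm{id}$. Minimality gives $m_i(B')=E_{\varepsilon_i}(u_i,B')$, so the lemma gives $\theta(x)\le\kappa$. Thus $\theta(x)\in\Lambda$ under $(Q)$ or $(W)$.

Under $(Q_0)$ alone, the lemma still applies at points where $\theta(x)<\kappa_1$. It gives $\theta(x)=0$, which is impossible on $S$. This completes (i).

It remains to prove (1.1). Assume $\rho=0$ and fix $\tau>0$. Shrinking $B$ slightly, we may assume that $\mu(\partial B)=0$. By Lemma 11 and differentiation of measures, $\mu$-almost every point of $B$ is the centre of arbitrarily small balls $B'\Subset B$ with $\mu(\partial B')=0$ and
$$\limsup_i\lambda_i^{-1}m_i(B')\le\int_{B'}(J_S\phi+\tau)\,d\mu.$$
By the Vitali–Besicovitch theorem, finitely many disjoint such balls cover $B$ up to $\mu$-measure $\tau$.

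In each of them replace $u_i$ by a map that almost attains $m_i(B')$. Then compose the whole map with $\phi^{-1}$. This is a competitor for $u_i$ in $B$, so in the limit
$$\mu(B)\le\int_B(J_S\phi+\tau)\,d\mu+C(\phi)\tau.$$
Let $\tau\to0$. ∎

## 6. Proof of Theorem 3

By covering and scaling, we may take $\Omega=B_{20}$ and $U=B_1$. By (2.1), we may assume that $\varepsilon$ is small. Write $e=e_\varepsilon(u)$.

Lemma 10, rescaled, gives constants $C_1,C_2,\eta_1$ such that, for $x\in B_1$ and $4\varepsilon\le r\le2$,
$$\Theta(x,r)\le C_1\log(r/\varepsilon),\tag{6.1}$$
$$\Theta(x,r)\le\eta_1\log(r/\varepsilon)\quad\Longrightarrow\quad\Theta(x,r/4)\le C_2.\tag{6.2}$$
The energy bound follows from (6.1).

Let $K$ be a large constant. For $x\in B_1$ and $K\varepsilon\le r\le1$, call $x$ *$r$-good* if the hypothesis of (6.2) holds, and *$r$-bad* otherwise.

**Step 1: two properties of bad points.** If $x$ is $r$-bad, then it is $s$-bad for all $4r\le s\le1$. Otherwise (6.2) and monotonicity would give $\Theta(x,r)\le C_2\le\eta_1\log K$.

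An $r$-bad point also satisfies
$$\mathcal P(B_{2r}(x))\ge cr^k.\tag{6.3}$$
Indeed, fix $h$ with $2^{k+1}C_0C_1h\le\eta_1/2$, and take $K\ge1/\varepsilon_h$. If $\mathcal P(B_{2r}(x))\le\eta_hr^k$, then Proposition 9(b) and (6.1) give
$$\Theta(x,r)\le\tfrac12\eta_1\log(r/\varepsilon)+C_h.$$
For large $K$, this makes $x$ an $r$-good point.

**Step 2: the $r$-bad points are covered by $Cr^{-k}$ balls of radius $4r$.** Let $x_1,\dots,x_N$ be a maximal $4r$-separated set of $r$-bad points. If $r\ge\varepsilon^{3/4}$, then
$$N\eta_1r^k\lambda/4\le E_\varepsilon(u,B_2)\le C\lambda,$$
as required.

Suppose that $r<\varepsilon^{3/4}$. By (2.2) and (6.1),
$$\int_{\sqrt\varepsilon}^1s^{-k}\mathcal P(B_s(x_j))\,\frac{ds}s\le C\lambda.$$
So there is $s_j\in[\sqrt\varepsilon,1]$ with $\mathcal P(B_{s_j}(x_j))\le Cs_j^k$. Since $s_j/5\ge4r$, the point $x_j$ is $(s_j/5)$-bad. Therefore
$$\mathcal P(B_{s_j}(x_j))\le C\lambda^{-1}E_\varepsilon(u,B_{s_j/5}(x_j)).$$
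Apply Vitali's covering lemma to the balls $B_{s_j/5}(x_j)$. Their union has potential energy at most $C\lambda^{-1}E_\varepsilon(u,B_2)\le C$. It contains the disjoint balls $B_{2r}(x_j)$, so (6.3) gives $Nr^k\le C$.

**Step 3: higher integrability at good points.** We claim that, for some $q>1$, every $r$-good point $x$ satisfies
$$\int_{B_{r/16}(x)}e^q\le Cr^{n-2q}.\tag{6.4}$$
Let $B_{3s}(y)\subset B_{r/8}(x)$. By (6.2) and monotonicity, $\Theta(y,2s)\le2^kC_2$. Choose $h$ with $2^nC_0h\le\vartheta$. For $s\ge K'\varepsilon$, with $K'$ a large constant, the map $u(y+s\,\cdot)$ satisfies (4.1). Proposition 9(a) then gives
$$\langle e\rangle_{B_s(y)}\le\vartheta\langle e\rangle_{B_{2s}(y)}+C\langle\sqrt e\rangle^2_{B_{2s}(y)}.$$

The same inequality holds for $s<K'\varepsilon$. In that range, differentiating the equation gives $|\Delta\nabla u|\le Cs^{-2}|\nabla u|$. The mean value inequality for subsolutions yields
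$$\sup_{B_s(y)}|\nabla u|\le C\langle|\nabla u|\rangle_{B_{2s}(y)}.$$
For the potential term we use
$$\sup_{B_s(y)}d(u)/\varepsilon\le\langle d(u)/\varepsilon\rangle_{B_s(y)}+2K'\sup_{B_s(y)}|\nabla u|.$$
Now (T6) and (6.2) give (6.4).

**Step 4: the weak estimate.** Let $r_j=2^{-j}$, and let $t=r_l^{-2}$ with $r_l\ge K\varepsilon$. By Step 2, the $r_l$-bad points have measure at most $Cr_l^2$.

Every other point of $B_1$ has a least index $j\le l$ at which it is $r_j$-good. Let $G_j$ be the set of points with least index $j$. For $j\ge1$ these points are $r_{j-1}$-bad. By Step 2, $G_j$ is covered by $Cr_j^{-k}$ balls of radius $r_j/16$ centred in $G_j$. This is also trivially true for $j=0$.

By (6.4), $\int_{G_j}e^q\le Cr_j^{2-2q}$. Hence
$$|B_1\cap\{e>t\}|\le Cr_l^2+Ct^{-q}\sum_{j\le l}r_j^{2-2q}\le C/t.$$
Since $e\le C\varepsilon^{-2}$ by (2.1), this bound extends to all $t>0$.

**Step 5: the potential.** On $\mathbb B$ we have
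$$D^2f\ge-C\sqrt f\,I,\qquad f\le C|Df|^2+Cf^2.$$
The first inequality holds because $D^2f\ge0$ on $\mathcal N$. The second follows from nondegeneracy near $\mathcal N$ and positivity of $f$ elsewhere. The equation gives
$$\Delta(f(u))\ge\varepsilon^{-2}|Df(u)|^2-C\sqrt{f(u)}\,e.$$
By Young's inequality, there is therefore a constant $C_3$ with
$$\varepsilon^{-2}f(u)\le C_3\Delta(f(u))+C\varepsilon^2e^2.$$
By Step 4,
$$\int_{B_1}e^2=\int_0^{C\varepsilon^{-2}}2t\,|B_1\cap\{e>t\}|\,dt\le C\varepsilon^{-2}.$$
Testing the preceding inequality with a cutoff gives $\mathcal P(B_{1/2})\le C$. A covering completes the proof. ∎

## 7. Proof of Theorem 1

An $L^1_{\rm loc}$ function has zero $k$-density at $\mathcal H^k$-almost every point [EG, §2.4]. So the "if" statements in (a) and (b) follow from Theorem 2. The "if" statement in (c) follows from Theorems 2 and 3.

For the converses, take $M$ so large that $y\cdot Df(y)\ge0$ for $|y|\ge M$. The radial retraction onto $\mathbb B$ then does not increase energy. Hence Dirichlet problems with data in $\mathbb B$ have minimizers with values in $\mathbb B$.

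### 7.1. Failure of quantization

Suppose that $(Q_\kappa)$ fails, and fix $\theta_0\in(\kappa,\kappa^+)$. There are constant-speed loops $\gamma_j$ with
$$|\gamma_j|_*=\kappa,\qquad A(\gamma_j)/\ell_j\to\infty,\qquad\text{where }\ell_j=\mathcal E(\gamma_j).$$
By Lemma 5, $\ell_j\to\infty$.

**Step 1: the choice of $\varepsilon_j$.** Let $I_j(t)$ be the minimum of $E_{e^{-t}}(\cdot,D)$ with boundary values $\gamma_j$. It is continuous in $t$, because
$$I_j(t)\le I_j(t')\le e^{2(t'-t)}I_j(t)\qquad\text{for }t\le t'.$$
By Lemma 6, for each fixed $j$ we have $I_j(t)<\theta_0t$ when $t$ is large.

Choose $\eta$, $R_0$ and $K$ with $(1+\eta)(\theta_0+3/R_0)<K<\kappa^+$. We claim that, for each fixed $R\ge R_0$,
$$I_j(R\ell_j)>\theta_0R\ell_j\qquad\text{for all large }j.$$
Otherwise, apply Lemma 7 along a subsequence to the minimizers at $t=R\ell_j$. There $E\le(\theta_0+3/R)t$ and $T\ge t-\log(Ct)$. So $(1+\eta)E/T\le K$ for large $j$. The lemma gives $A(\gamma_j)\le C(R)\ell_j$, a contradiction.

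A diagonal choice and the intermediate value theorem now give, along a subsequence, numbers $t_j$ with
$$I_j(t_j)=\theta_0t_j,\qquad\ell_j=o(t_j).$$
Put $\varepsilon_j=e^{-t_j}$.

**Step 2: concentrated boundary data.** Choose $s_j\to0$ with $\ell_j\log(1/s_j)=o(t_j)$. Define $w_j$ on $D$ by shrinking a planar minimizer to $D_{s_j}$ and setting $w_j(y)=\gamma_j(y/|y|)$ elsewhere. Then
$$E_{\varepsilon_j}(w_j,D_{s_j})\le\theta_0t_j,\qquad E_{\varepsilon_j}(w_j,D\setminus D_{s_j})=o(t_j).\tag{7.1}$$

Let $u_j$ minimize $E_{\varepsilon_j}$ in $\Omega=D\times B_1^k$, with the boundary values of $(y,z)\mapsto w_j(y)$. Put
$$e'_j=\tfrac12|\nabla_yu_j|^2+\varepsilon_j^{-2}f(u_j).$$
For almost every $z$, the slice $u_j(\cdot,z)$ has trace $\gamma_j$. So $\int_De_j'(y,z)\,dy\ge\theta_0t_j$. On the other hand, comparison with $w_j$ gives $E_{\varepsilon_j}(u_j,\Omega)\le(\theta_0\omega_k+o(1))t_j$. It follows that
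$$\int_\Omega|\nabla_zu_j|^2=o(t_j),\qquad t_j^{-1}\int_De_j'(y,\cdot)\,dy\to\theta_0\quad\text{in }L^1(B_1^k).\tag{7.2}$$

**Step 3: the concentration propagates into $\Omega$.** Extend $u_j$ by $w_j(y)$ for $|z|\ge1$, and set
$$v_j(y,z)=u_j\big(y,(1+|y|^2)z\big),\qquad\alpha(y)=(1+|y|^2)^{-k}.$$
Then $v_j=u_j$ on $\partial\Omega$. Change variables to $z'=(1+|y|^2)z$. By (7.2) and Cauchy–Schwarz, all terms involving $\nabla_zu_j$ contribute $o(t_j)$. Thus
$$E_{\varepsilon_j}(v_j,\Omega)=\int_\Omega\alpha\,e_j'+\omega_k\int_D(1-\alpha)\,e_{\varepsilon_j}(w_j)\,dy+o(t_j).$$
The middle term is $o(t_j)$ by (7.1), since $1-\alpha\le ks_j^2$ on $D_{s_j}$. Minimality of $u_j$ therefore gives
$$\int_\Omega(1-\alpha)\,e_j'=o(t_j).$$

Since $\alpha(y)<1$ for $y\ne0$, this and (7.2) show that
$$\mu_j\rightharpoonup\theta_0\mathcal H^k\llcorner(\{0\}\times B_1^k).$$
This proves the last assertion of Theorem 1. Since $\theta_0\notin\Lambda$, it gives the converse in (a). Taking $\kappa=0$ and $\theta_0$ arbitrarily small gives the converse in (b).

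### 7.2. Infinite groups produce diffuse energy

Suppose that $\pi_1(\mathcal N)$ is infinite. Fix a small $\tau>0$, let $\varepsilon_i\to0$, and put $a_i=\sqrt{\tau\lambda_i}$. The universal cover has infinite diameter. So there are unit-speed geodesics $c_i:\mathbb R\to\mathcal N$ whose lifts are minimizing on $[-2a_i,2a_i]$.

Let $u_i$ minimize the energy in $B_1$ with boundary values $c_i(a_ix_1)$, and extend it by that map outside $B_1$. Its energy in $[-2,2]^n$ is at most $C\tau\lambda_i$.

For $(x_2,x'')\in B^{n-1}_{1/2}$, consider the rectangle
$$R=[-2,2]\times[x_2,2]\times\{x''\}.$$
By Fubini, for at least half of these parameters,
$$E_{\varepsilon_i}(u_i,R)+E_{\varepsilon_i}(u_i,\partial R)\le C\tau\lambda_i.$$
If $\tau$ is small and $i$ is large, Corollary 8 shows that $\Pi u_i|_{\partial R}$ is contractible.

The map $u_i$ is constant on each vertical side of $R$, and it traces $c_i|_{[-2a_i,2a_i]}$ on the top side. So $\Pi u_i$ has length at least $4a_i$ on the bottom side. The part of that side outside $B_1$ contributes at most $3a_i$. Integrating over the parameters gives
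$$\int_{B_1}|\nabla u_i|\ge c\sqrt{\tau\lambda_i}.$$

Along an admissible subsequence, $\lambda_i^{-1/2}|\nabla u_i|$ therefore has a nonzero weak limit $g$ in $L^2(B_1)$. Since $\mu\ge\frac12g^2dx$, the support of $\mu$ has positive Lebesgue measure. This proves the converse in (c). ∎
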